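\documentclass[12pt]{article}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{mathtools}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{example}{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\bH}{\mathbf H}
\newcommand{\bN}{\mathbf N}
\newcommand{\cP}{\mathcal P}
\newcommand{\diff}{\,\mathrm{d}}
\newcommand{\eto}{\mathrm{e}}
\DeclareMathOperator{\trace}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Decay of Averaged Propagators\\ at Arbitrary Disorder\\
with applications to the correlated Lloyd model}
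\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider Schr\"odinger operators on $\Z^d$ whose potential is obtained from
independent Cauchy, Gaussian or symmetric $\alpha$-stable variables,
$1\le\alpha\le2$, through a summable kernel with uniformly positive row sums.
The entries of the kernel may have either sign.
We prove that the averaged propagator decays exponentially in time, in every
dimension and at every positive disorder strength.
Hence the density of states is analytic in a strip, and the averaged Green's
function decays exponentially at all energies.
The proof replaces the static disorder, through an exact identity, by a
potential that is slowly resampled in time.
For the Lloyd model with negative correlations of finite range, we show that the
distance between the density of states and the exact formula is bounded above
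and below by multiples of the mean negative part of the kernel.
No constant depends on the volume.
\end{abstract}

\section{Introduction}

The density of states of a random Schr\"odinger operator is expected to be as
regular in the metallic phase as in the insulating one. In dimension $d\ge2$,
however, the known proofs of smoothness rely on strong disorder, on extreme
energies, on localization, or on special properties of the Cauchy distribution.
This paper gives a proof that works at all energies and all disorder strengths.

Let $\Lambda\subset\Z^d$ be a finite set and let $|\cdot|$ be the $l^1$ norm on
$\Z^d$. We identify vectors in $\C^\Lambda$ with multiplication operators, and
study on $l^2(\Lambda)$ the operator
\begin{equation}\label{eq:H}
H_\Lambda=H_0+\lambda V,\qquad
(H_0\psi)_j=v_j\psi_j-\sum_{k\in\Lambda:|k-j|=1}\psi_k .
\end{equation}
Here $\lambda>0$, and $v\in\R^\Lambda$ is an arbitrary deterministic potential.
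The operator $-\Delta$ with Dirichlet or Neumann boundary terms is of the form
$H_0$, with $0\le v_j\le 4d$. The random potential is linearly correlated:
\begin{equation}\label{eq:V}
V_j=\sum_{k\in\Z^d}T_{jk}W_k ,\qquad
\hat T_j\coloneqq\sum_{k\in\Z^d}T_{jk},\qquad j\in\Lambda,
\end{equation}
where $T_{jk}\in\R$ and the $W_k$ are i.i.d.\ with law $\mu$. The choice
$T_{jk}=\delta_{jk}$ gives the Anderson model.

For $\im z>0$ the averaged Green's function is
\begin{equation}\label{eq:laplace}
\bar G_\Lambda(z)\coloneqq\E[(z-H_\Lambda)^{-1}]
=-i\int_0^\infty\eto^{izt}\,\E[\eto^{-itH_\Lambda}]\diff t ,
\end{equation}
and the averaged density of states $\bar\rho_\Lambda$, when it exists, is
determined by
\begin{equation}\label{eq:dos}
\int_\R\eto^{-itE}\bar\rho_\Lambda(E)\diff E
=\frac1{|\Lambda|}\trace\E[\eto^{-itH_\Lambda}] .
\end{equation}
Both are therefore controlled by the decay of the averaged propagator
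$\E[\eto^{-itH_\Lambda}]$.

We will use a classical expansion of this average over paths (see e.g.\
\cite{CL}). To a nearest neighbour path $x_0,\dots,x_n$ in $\Lambda$ and waiting
times $s_0,\dots,s_n\ge0$ with sum $t$ we attach the local times
$\ell_j=\sum_{p:x_p=j}s_p$. For a continuous function $f$ on the simplex
$\{\ell\in[0,\infty)^\Lambda:\sum_j\ell_j=t\}$ we define the matrix
\begin{equation}\label{eq:P}
\cP_t[f]_{xy}\coloneqq\sum_{n\ge0}i^n\sum_{x=x_0,\dots,x_n=y}\
\int_{s_0+\dots+s_n=t}\eto^{-i\ell\cdot v}f(\ell)\diff s_1\cdots\diff s_n .
\end{equation}

\begin{theo}[Path expansion]\label{theo:path}
Let $t\ge0$. For every $q\in\C^\Lambda$ and every real random vector $V$,
\[
\eto^{-it(H_0+q)}=\cP_t[\eto^{-i\ell\cdot q}],\qquad
\E[\eto^{-itH_\Lambda}]=\cP_t\big[\E[\eto^{-i\lambda\ell\cdot V}]\big].
\]
If no path with fewer than $n_0$ steps contributes to $\cP_t[f]_{xy}$, then
\begin{equation}\label{eq:speed}
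|\cP_t[f]_{xy}|\le\eto^{2\eto dt-n_0}\sup|f| .
\end{equation}
\end{theo}

\begin{proof}
The first formula is the Dyson series in the hopping term. The $n$-th term of
\eqref{eq:P} is bounded by $\sup|f|\,(2dt)^n/n!$. This allows us to average term
by term. Inserting the factor $\eto^{n-n_0}\ge1$ gives \eqref{eq:speed}.
\end{proof}

In the Lloyd model $\mu$ is the Cauchy law $\pi^{-1}(1+x^2)^{-1}\diff x$, so that
\begin{equation}\label{eq:cauchy}
\E[\eto^{-i\lambda\ell\cdot V}]=\exp\Big(-\lambda\sum_k|(T^t\ell)_k|\Big).
\end{equation}
If all $T_{jk}\ge0$, the exponent equals $-\lambda\,\ell\cdot\hat T$. One then
obtains the exact formula $\bar G_\Lambda(z)=(z+i\lambda\hat T-H_0)^{-1}$ of
Lloyd \cite{Lloyd} and Simon \cite{Simon}; see \cite{KK,Dolai} for extensions.

Less is known when $T$ has negative entries. Disertori and Lager \cite{DL} used
supersymmetric polar coordinates to treat a single pair of small negative entries
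$-\delta^2$. They showed that the exact formula for $\trace\bar G_\Lambda$ holds
up to a relative error $O(\delta^2(1+\lambda^{-1})^2)+O(|\Lambda|^{-1})$.
Recently Disertori, Fresta and Schonlau \cite{DFS} allowed negative entries at
every site, for a class of laws that includes the stable ones. They proved that
the density of states is $C^\infty$ if the positive part of $T$ dominates the
negative part and $\lambda$ is sufficiently large. Wegner estimates for
sign-changing kernels go back to \cite{KV,Ves} and the works cited there.

Similar restrictions are present for independent potentials. Smoothness or
analyticity of the density of states is known in $d=1$ \cite{CK}, at strong
disorder or large energy \cite{CFS,BCKP}, and in the region of localization
\cite{DKM}. Exponential decay of $\bar G_\Lambda$ up to the real axis was proved
by Sj\"ostrand and Wang \cite{SW} for certain perturbations of the Cauchy law.
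Fresta \cite{Fresta} proved it for a class containing the Gaussian law, at strong
disorder, or at weak disorder outside the spectrum of the free operator.
Duerinckx and Shirley \cite{DS} studied the expected exponential decay in time by
Mourre theory on the probability space, and obtained decay on the kinetic time
scale.

Our main result, Theorem \ref{theo:main}, is the bound
\[
\big\|\E[\eto^{-itH_\Lambda}]\big\|\le2\eto^{-m|t|}
\qquad\text{for every }\lambda>0,
\]
with $m>0$ independent of $\Lambda$ and $v$. It requires only that $T$ be
summable with uniformly positive row sums, and it covers the Cauchy law, the
Gaussian law and all symmetric stable laws between them. For the Lloyd model it
removes the strong disorder assumption from \cite{DFS} and replaces smoothness by
analyticity. To our knowledge it is new also for independent Gaussian potentials
in $d\ge2$. We then use it to find the order of the error in the exact formula,
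for any number of negative entries.

The proof does not use supersymmetry. We represent the average by a semigroup on
an augmented Hilbert space, of the kind introduced by Pillet \cite{Pillet} and
developed by Kang and Schenker \cite{KS} for potentials that depend on time
through a Markov process. The process that occurs here is the Kubo--Anderson jump
process \cite{Anderson,Kubo}. The new point is that \emph{static} disorder is
exactly equivalent to such a process with a small jump rate $\gamma$, up to an
amplification at rate $\varepsilon\gamma$, where $\varepsilon$ is as small as we
wish. The jumps damp the averaged wave at a rate $c\gamma$ with $c$ independent
of $\varepsilon$, so the damping prevails.

\paragraph{Overview of this article.}
Section \ref{sec:main} contains the statements, each with a short indication of
the argument. The general results are in Section \ref{sec:main1} and are proved
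in Section \ref{sec:decay}. The results on the Lloyd model are in Section
\ref{sec:main2} and are proved in Section \ref{sec:lloyd}. Appendix
\ref{app} supplies the facts on semigroups and stable laws that we need.

\section{Main results}\label{sec:main}

\subsection{Resampling and exponential decay}\label{sec:main1}

We start from two reference laws $\nu_\beta$, $\beta\in\{1,2\}$: the hyperbolic
secant law and the standard Gaussian law. Their densities and Fourier transforms
are
\[
p_1(x)=\frac1{2\cosh(\pi x/2)},\quad \hat\nu_1(t)=\frac1{\cosh t},\qquad
p_2(x)=\frac{\eto^{-x^2/2}}{\sqrt{2\pi}},\quad \hat\nu_2(t)=\eto^{-t^2/2}.
\]
Let $Y=(Y_k)_{k\in\Lambda}$ be i.i.d.\ with law $\nu_\beta$, and let
$w\in[0,\infty)^{\Lambda\times\Lambda}$. We consider first the potential
$(wY)_j=\sum_kw_{jk}Y_k$, and set $\hat w_j=\sum_kw_{jk}$.

Given a probability measure $\tilde\nu$ on $\R$, let
\[
\mathcal H=L^2\big(\R^\Lambda,\tilde\nu^{\otimes\Lambda};l^2(\Lambda)\big),
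\]
with elements $\Psi=(\Psi_j(X))_{j\in\Lambda}$. Let $J:l^2(\Lambda)\to\mathcal H$
be the isometric embedding as constant functions. Let $\Pi_k$ be the orthogonal
projection that integrates out $X_k$, and $Q_k=1-\Pi_k$. We define
\begin{equation}\label{eq:HN}
(\bH\Psi)(X)=(H_0+wX)\Psi(X),\qquad
(\bN\Psi)_j=\sum_{k\in\Lambda}w_{jk}Q_k\Psi_j .
\end{equation}
The operator $\bH$ is self-adjoint on its maximal domain, and
$0\le\bN\le\max_j\hat w_j$.

\begin{theo}[Resampling representation]\label{theo:rep}
There is an absolute constant $C_1\ge3$ with the following property. Let
$\beta\in\{1,2\}$, $0<\varepsilon\le\frac12$ and
$\gamma=\exp(-C_1\varepsilon^{-\beta/2})$. Then there is a probability measure
$\tilde\nu$, depending only on $\beta$ and $\varepsilon$, such that
\begin{equation}\label{eq:spread}
\tilde\nu\big([x-\tfrac18,x+\tfrac18]\big)\le\tfrac12\qquad\forall x\in\R,
\end{equation}
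and such that for all $\Lambda$, $v$, $w$ as above and all $t\ge0$
\begin{equation}\label{eq:rep}
\E[\eto^{-it(H_0+wY)}]
=J^*\exp\big(t(-i\bH-\gamma\bN+\varepsilon\gamma\hat w)\big)J .
\end{equation}
\end{theo}

\begin{proof}
See Section \ref{sec:rep}.
\end{proof}

\begin{example}
Let $\Lambda$ be one point, $v=0$ and $w=1$. Then $-\gamma\bN$ generates the
stationary process $X(s)$ that is redrawn from $\tilde\nu$ at rate $\gamma$. For
$\beta=2$, Eq.\ \eqref{eq:rep} reads
\[
\eto^{-t^2/2}=\eto^{\varepsilon\gamma t}\,
\E\Big[\exp\Big(-i\int_0^tX(s)\diff s\Big)\Big],\qquad t\ge0 .
\]
\end{example}

The representation yields decay as soon as each $Y_k$ acts on the site $k$ and on
all its neighbours.

\begin{theo}\label{theo:overlap}
Let $a>0$ and $L\ge1$. Assume that $w$ has non-negative entries, that
$w_{jk}\ge a$ for $|j-k|\le1$, and that $\hat w_j\le La$ for all $j$. Then
\[
\big\|\E[\eto^{-it(H_0+wY)}]\big\|
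\le2\exp\big(-c\,a\,\eto^{-Ca^{-\beta}}|t|\big)\qquad\forall t\in\R,
\]
where $c,C>0$ depend only on $d$ and $L$.
\end{theo}

\begin{proof}[Idea of the proof]
If $\bN\Psi=0$, then neither $\Psi_j$ nor its neighbours depend on $X_j$. The
equation $\bH\Psi=E\Psi$ at the site $j$ contains the term $w_{jj}X_j\Psi_j$, so
it forces $\Psi_j=0$. A quantitative version shows that $\gamma\bN$ damps every
state at a rate proportional to $\gamma$. See Section \ref{sec:overlap}.
\end{proof}

We now return to the potential \eqref{eq:V}.

\begin{defi}\label{def:type}
A probability measure $\mu$ on $\R$ is \emph{of type $\beta$} if it is a
convolution $\mu_0*\mu_1$ of probability measures, where
\begin{itemize}
\item for $\beta=1$: $\mu_0$ has a density $\eto^{-U}$, and $U:\R\to\R$ extends
holomorphically, with bounded derivative, to a strip around $\R$;
\item for $\beta=2$: $\mu_0$ is a non-degenerate Gaussian law.
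\end{itemize}
\end{defi}

The Cauchy law is of type 1, since $U'(z)=2z/(1+z^2)$. So are the Student,
logistic and hyperbolic secant laws, and the symmetric $\alpha$-stable laws with
$1\le\alpha<2$ (Lemma \ref{lem:stable}).

On the kernel we assume that, for some $u\in l^1(\Z^d)$ and $\tau>0$,
\begin{equation}\label{eq:T}
|T_{jk}|\le u(j-k),\qquad\hat T_j\ge\tau
\qquad\forall j\in\Lambda,\ k\in\Z^d .
\end{equation}
If infinitely many entries are non-zero, we also assume that the partial sums
over $|k|\le n$ in \eqref{eq:V} converge in probability. This is automatic if
$\mu$ is the Cauchy law or has a first moment.

\begin{theo}[Decay at arbitrary disorder]\label{theo:main}
Let $\mu$ be of type $\beta$ and let $T$ satisfy \eqref{eq:T}. There are $c,C>0$,
depending only on $d,\mu,u,\tau$, such that for all $\lambda>0$, all finite
$\Lambda$, all $v\in\R^\Lambda$ and all $t\in\R$
\begin{equation}\label{eq:main}
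\big\|\E[\eto^{-itH_\Lambda}]\big\|\le2\eto^{-m|t|},\qquad
m=m(\lambda)\coloneqq c\,\lambda\,\eto^{-C\lambda^{-\beta}} .
\end{equation}
\end{theo}

\begin{proof}[Idea of the proof]
We show that $W$ has the same law as $W'+SY$, with $Y$ independent of $W'$, for
every matrix $S$ with small row and column sums. We choose $S$ slowly varying, so
that $w=\lambda TS$ has positive entries. Then we condition on $W'$ and apply
Theorem \ref{theo:overlap}. See Section \ref{sec:proofmain}.
\end{proof}

\begin{cor}\label{cor:dos}
Under the same assumptions, set $\theta(m)\coloneqq m/(2m+4\eto d)$.
\begin{enumerate}[(i)]
\item $\bar G_\Lambda$ continues holomorphically to $\im z>-m$, and
\[
|\bar G_\Lambda(z)_{xy}|\le\frac8m\,\eto^{-\theta(m)|x-y|}
\qquad\text{for }\im z\ge-\frac m4 .
\]
\item $\bar\rho_\Lambda$ exists and continues holomorphically to $|\im E|<m$. On
$\R$ we have $|\partial_E^n\bar\rho_\Lambda|\le n!\,m^{-n-1}$ for all $n\ge0$.
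\item Every weak limit of the measures $\bar\rho_\Lambda(E)\diff E$ has a density
with the properties in (ii). In particular this holds for the density of states
of $-\Delta+\lambda V$ on $\Z^d$ when $T$ is periodic.
\end{enumerate}
\end{cor}

\begin{rem}
For the Cauchy law, the hypotheses of the main theorem of \cite{DFS} imply
\eqref{eq:T} for $T$ or for $-T$. The same is true for symmetric stable laws with
$1<\alpha\le2$ if the rows of $T$ are summable. In these cases Corollary
\ref{cor:dos} contains the bounds $c_n\lambda^{-n-1}$ of \cite{DFS}, because
$m(\lambda)\ge c\,\eto^{-C}\lambda$ for $\lambda\ge1$. At strong disorder
\cite{DFS} also covers laws and kernels that we do not treat, such as stable laws
with $\alpha<1$. For those laws \eqref{eq:main} fails already when $|\Lambda|=1$.

We do not expect the rate $m$ to be optimal as $\lambda\to0$; for the
uncorrelated Lloyd model the true rate is $\lambda$. Our results concern the
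average of a single Green's function and say nothing about the spectral type.
\end{rem}

\subsection{Applications to the Lloyd model}\label{sec:main2}

Let $\mu$ be the Cauchy law. We compare $\bar G_\Lambda$ and $\bar\rho_\Lambda$
with the exact formulas
\[
G^{\rm ex}_\Lambda(z)\coloneqq(z+i\lambda\hat T-H_0)^{-1},\qquad
\rho^{\rm ex}_\Lambda(E)\coloneqq
-\frac1{\pi|\Lambda|}\im\trace G^{\rm ex}_\Lambda(E).
\]
With $x_-=\max(-x,0)$, we measure the negative correlations by
\[
\kappa_k\coloneqq\sum_{j\in\Lambda}(T_{jk})_-,\qquad
\kappa\coloneqq\frac1{|\Lambda|}\sum_{k\in\Z^d}\kappa_k .
\]

\begin{theo}\label{theo:lloyd}
Let $\lambda>0$. Assume that $T$ satisfies \eqref{eq:T} and that $T_{jk}\ge0$ for
$|j-k|>r$. There are $c,C>0$, depending only on $d,u,\tau,r,\lambda$, such that
\begin{equation}\label{eq:local}
\big|\bar G_\Lambda(z)_{xy}-G^{\rm ex}_\Lambda(z)_{xy}\big|
\le C\sum_k\kappa_k\,\eto^{-c(|x-k|+|k-y|)}
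\end{equation}
for all $x,y\in\Lambda$ and $\im z\ge0$. If $|v_j|\le4d$ for all $j$, as for
$H_0=-\Delta$, then
\begin{equation}\label{eq:twosided}
c\,\kappa\le\sup_{E\in\R}
\big|\bar\rho_\Lambda(E)-\rho^{\rm ex}_\Lambda(E)\big|\le C\kappa .
\end{equation}
\end{theo}

\begin{proof}[Idea of the proof]
We interpolate linearly between the exponent in \eqref{eq:cauchy} and
$-\lambda\,\ell\cdot\hat T$. The derivative along the interpolation is a
superposition of averaged propagators with modified $v$, and Theorem
\ref{theo:main} is uniform in $v$. The lower bound comes from short times. See
Section \ref{sec:lloyd1}.
\end{proof}

No smallness of $\kappa$ is assumed. Within this class of kernels, the exact
formula for the density of states holds if and only if $T$ has no negative entry.

\begin{example}
Let $T_{jj}=1$, let $T_{jk}=-\delta^2$ for \emph{all} pairs of nearest neighbours,
and let $T_{jk}=0$ otherwise. If $2d\delta^2<1$, the density of states is
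analytic for every $\lambda>0$. For $4d\delta^2\le1$, its distance from the exact
formula lies between $c\delta^2$ and $C\delta^2$, with $c,C$ depending only on
$d$ and $\lambda$.
\end{example}

In the toy model of \cite{DL}, $T$ is the identity except for two entries
$T_{12}=T_{21}=-\delta^2$, where $1,2\in\Lambda$ are neighbouring sites. Here the
constants can be taken polynomial in $\lambda^{-1}$.

\begin{theo}[One negative pair]\label{theo:toy}
For this kernel, with $\delta^2\le\frac12$, we have for all $\lambda>0$ and
$\im z\ge0$
\[
\big|\trace\bar G_\Lambda(z)-\trace G^{\rm ex}_\Lambda(z)\big|
\le C_d\,\delta^2\lambda^{-1}(1+\lambda^{-1})^d ,
\]
where $C_d$ depends only on $d$.
\end{theo}

\begin{proof}
See Section \ref{sec:lloyd2}.
\end{proof}

For $H_0=-\Delta$, fixed $\lambda$ and bounded $E$, the trace of
$G^{\rm ex}_\Lambda(E)$ is of order $|\Lambda|$. The relative error is therefore
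$O(\delta^2|\Lambda|^{-1})$, where \cite{DL} gives
$O(\delta^2)+O(|\Lambda|^{-1})$.

\section{Resampling and exponential decay}\label{sec:decay}

\subsection{Proof of Theorem \ref{theo:rep}}\label{sec:rep}

We treat one site first. On $L^2(\tilde\nu)$, let $X$ be multiplication by the
variable, let $\Pi$ be the projection onto the constants, and let $Q=1-\Pi$.

\begin{lemma}\label{lem:onesite}
One can choose $C_1\ge3$ so that, for $\beta,\varepsilon,\gamma$ as in Theorem
\ref{theo:rep}, there is a probability measure $\tilde\nu$ satisfying
\eqref{eq:spread} and
\begin{equation}\label{eq:onesite}
\langle1,\eto^{-isZ}1\rangle_{L^2(\tilde\nu)}=\hat\nu_\beta(s)
\quad\forall s\ge0,\qquad Z\coloneqq X-i\gamma Q+i\varepsilon\gamma .
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $\beta$.

\paragraph{Continuation of the Cauchy transform.}
The function $\hat\nu$ and each of its derivatives are $O(\eto^{-t})$ as
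$t\to\infty$. Hence
\[
g(z)\coloneqq-i\int_0^\infty\eto^{izt}\hat\nu(t)\diff t
\]
is holomorphic for $\im z>-1$. For $\im z>0$ it equals
$\int(z-x)^{-1}\diff\nu(x)$, so $\im g<0$ there. On the real axis
$\im g(x)=-\pi p(x)<0$. Moreover $|g|\le\int_0^\infty\hat\nu\le\pi/2$ for
$\im z\ge0$. Thus $F\coloneqq1/g$ satisfies
\begin{equation}\label{eq:Freal}
\im F(x)=\pi p(x)|g(x)|^{-2}\ge p(x)\qquad\forall x\in\R .
\end{equation}

Integration by parts gives $zg(z)=1+h(z)$ with
$h(z)=\int_0^\infty\eto^{izt}\hat\nu'(t)\diff t$. At $t=0$ the function
$\hat\nu'(t)$ vanishes, and $t\hat\nu'(t)$ vanishes to second order. Further
integrations by parts give $h(z)=O(|z|^{-2})$ and $h'(z)=O(|z|^{-3})$ as
$|z|\to\infty$, uniformly in $\im z\ge-\frac12$. In that region, therefore,
\begin{equation}\label{eq:Fasymp}
F(z)=z+O(|z|^{-1}),\qquad F'(z)=1+O(|z|^{-2}).
\end{equation}
In particular the zeros of $g$ in $\im z\ge-\frac12$ form a compact set, which
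does not meet the closed upper half-plane. So there are $y_0\in(0,\frac12)$ and
$C_0\ge1$ such that $g$ has no zeros in $\im z\ge-y_0$ and
\[
|F'(x-iy)|\le1+\frac{C_0}{1+x^2}\qquad\forall x\in\R,\ 0\le y\le y_0 .
\]
Together with \eqref{eq:Freal} this gives, for the same $x$ and $y$,
\begin{equation}\label{eq:Fbelow}
\im F(x-iy)\ge p(x)-y-\frac{C_0\,y}{1+x^2} .
\end{equation}
By the explicit form of $p$, we can fix $C_1\ge3$ so that $\gamma\le y_0$ and
$C_0\gamma\le p(\sqrt{C_0/\varepsilon})$ for all $\varepsilon\le\frac12$. Let
$0\le y\le\gamma$. If $x^2\le C_0/\varepsilon$, the last fraction in
\eqref{eq:Fbelow} is at most $p(x)$. Otherwise it is at most $\varepsilon y$. In
both cases
\begin{equation}\label{eq:key}
\im F(x-iy)\ge-(1+\varepsilon)y .
\end{equation}

\paragraph{Construction of $\tilde\nu$.}
Set $\eta=(1-\varepsilon)\gamma$. Since $(1+\varepsilon)\eta<\gamma$, Eq.\
\eqref{eq:key} shows that $\im F(z)>-\gamma$ for $\im z>-\eta$. Hence
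\[
\tilde g(\zeta)\coloneqq\frac1{F(\zeta-i\eta)+i\gamma}
\]
is holomorphic with negative imaginary part for $\im\zeta>0$. By
\eqref{eq:Fasymp}, $iy\,\tilde g(iy)\to1$ as $y\to\infty$. By the Herglotz
representation theorem \cite[Appendix B]{AW}, a function with these properties
has the form $\tilde g(\zeta)=\int(\zeta-x)^{-1}\diff\tilde\nu(x)$ for a
probability measure $\tilde\nu$.

Since $\eta\le\eto^{-3}<\frac18$, the point $z=x+\frac i8-i\eta$ lies in the upper
half-plane, where $|F(z)+i\gamma|\ge|F(z)|\ge2/\pi$. Therefore
\[
\tilde\nu\big([x-\tfrac18,x+\tfrac18]\big)
\le\tfrac14\big|\im\tilde g(x+\tfrac i8)\big|\le\tfrac\pi8<\tfrac12 .
\]

Finally $Z=X-i\eta+i\gamma\Pi$. For $\im z>\gamma$, the resolvent identity shows
that $g_Z(z)=\langle1,(z-Z)^{-1}1\rangle$ satisfies
\[
g_Z(z)=\tilde g(z+i\eta)+i\gamma\,\tilde g(z+i\eta)\,g_Z(z).
\]
Thus $1/g_Z(z)=1/\tilde g(z+i\eta)-i\gamma=F(z)$, that is, $g_Z=g$. The two sides
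of \eqref{eq:onesite} are continuous and have the same Laplace transform, so they
are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:rep}]
Let $A$ be the adjacency matrix of $\Lambda$, and let $Z_k$ be the operator $Z$
acting on the variable $X_k$. Then
\[
-i\bH-\gamma\bN+\varepsilon\gamma\hat w=iA-i\bigoplus_{j\in\Lambda}\mathbf V_j,
\qquad\mathbf V_j=v_j+\sum_kw_{jk}Z_k .
\]
Here $\mathbf V_j$ is the sum of a self-adjoint multiplication operator and a
bounded operator. The exponential of each summand is a tensor product over $k$,
so the Trotter formula gives
$\eto^{-is\mathbf V_j}=\eto^{-isv_j}\bigotimes_k\eto^{-isw_{jk}Z}$.

We expand the right-hand side of \eqref{eq:rep} in a Dyson series in the bounded
operator $iA$. Apart from the factor $i^n$, a path with local times $\ell$
contributes
\[
\Big\langle1,\prod_{p=0}^n\eto^{-is_p\mathbf V_{x_p}}1\Big\rangle
=\eto^{-i\ell\cdot v}\prod_k\big\langle1,\eto^{-i(w^t\ell)_kZ}1\big\rangle
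=\eto^{-i\ell\cdot v}\,\E[\eto^{-i\ell\cdot wY}] .
\]
The last step uses \eqref{eq:onesite}, which applies because $(w^t\ell)_k\ge0$.
Theorem \ref{theo:path} now gives \eqref{eq:rep}.
\end{proof}

\subsection{Proof of Theorem \ref{theo:overlap}}\label{sec:overlap}

The next lemma says that an approximate eigenfunction of $\bH$ cannot avoid the
damping. It uses no property of $\tilde\nu$ other than \eqref{eq:spread}, so its
constants do not depend on $\varepsilon$ or $\gamma$.

\begin{lemma}\label{lem:hautus}
Let $\tilde\nu$ satisfy \eqref{eq:spread}. Let $w$ have non-negative entries,
with $w_{jk}\ge a$ for $|j-k|\le1$. There is $C_2=C_2(d)$ such that for all
$E\in\R$ and all $\Psi$ in the domain of $\bH$
\[
\|\Psi\|^2\le\frac{C_2^2}{a^2}\|(\bH-E)\Psi\|^2
+\frac{C_2(1+a^{-2})}a\langle\Psi,\bN\Psi\rangle .
\]
\end{lemma}

\begin{proof}
Set $\Phi=(\bH-E)\Psi$ and $b_j=v_j-E+(wX)_j$. Then
\begin{equation}\label{eq:site}
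b_j\Psi_j=f_j,\qquad f_j\coloneqq\Phi_j+\sum_{k\in\Lambda:|k-j|=1}\Psi_k .
\end{equation}
Let $R=4d+a$, and let $\chi_j$ be the indicator function of $\{|b_j|\le R\}$. By
\eqref{eq:site},
$\|(1-\chi)\Psi\|\le\|f\|/R\le\|\Phi\|/a+\|\Psi\|/2$. Hence
\begin{equation}\label{eq:large}
\|\Psi\|\le2\|\chi\Psi\|+\tfrac2a\|\Phi\| .
\end{equation}

Fix $j$, and let $X_j'$ be an independent copy of $X_j$. A prime on a function
means that $X_j$ is replaced by $X_j'$. Subtracting the primed version of
\eqref{eq:site} from the unprimed one, we get
\[
(b_j-b_j')\Psi_j=f_j-f_j'-b_j'(\Psi_j-\Psi_j') .
\]
On the event $|X_j-X_j'|>\frac18$ we have $|b_j-b_j'|\ge a/8$. If also
$\chi_j=1$, then $|b_j'|\le R+|b_j-b_j'|$. On this event, therefore,
\[
\chi_j|\Psi_j|\le\tfrac8a|f_j-f_j'|+\big(1+\tfrac{8R}a\big)|\Psi_j-\Psi_j'| .
\]
By \eqref{eq:spread}, the event has conditional probability at least $\frac12$
given $X$. Moreover $\E|h-h'|^2=2\|Q_jh\|^2$ for every square integrable $h$.
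Taking $L^2$ norms, we obtain
\begin{align*}
\|\chi_j\Psi_j\|
&\le\tfrac{16}a\|Q_jf_j\|+\big(18+\tfrac{64d}a\big)\|Q_j\Psi_j\|\\
&\le\tfrac{16}a\|\Phi_j\|
+\big(18+\tfrac{64d}a\big)\sum_{k\in\Lambda:|k-j|\le1}\|Q_j\Psi_k\| .
\end{align*}
We square and sum over $j$. Since
\[
a\sum_{j,k:|k-j|\le1}\|Q_j\Psi_k\|^2\le\sum_{j,k}w_{kj}\|Q_j\Psi_k\|^2
=\langle\Psi,\bN\Psi\rangle ,
\]
the Cauchy--Schwarz inequality and \eqref{eq:large} give the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:overlap}]
By taking adjoints we may assume $t\ge0$. Let $\varepsilon\le\frac12$, and take
$\gamma$ and $\tilde\nu$ from Theorem \ref{theo:rep}. By Lemma \ref{lem:hautus},
we can apply Lemma \ref{lem:damped} with
\[
M=C_2/a,\qquad K=C_2(1+a^{-2})/a,\qquad b=La .
\]
Since $\gamma\le1$, it gives
\[
\|\eto^{t(-i\bH-\gamma\bN)}\|\le2\eto^{-\omega_0t},\qquad
\omega_0\coloneqq\frac{c_3\,\gamma\,a}{1+a^{-2}},
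\]
where $c_3\in(0,1]$ depends only on $d$ and $L$. As $c_3$ does not depend on
$\varepsilon$, we may now choose
\[
\varepsilon=\frac{c_3}{4L(1+a^{-2})} .
\]
Then $\|\varepsilon\gamma\hat w\|\le\omega_0/4$. By \eqref{eq:perturb}, the
right-hand side of \eqref{eq:rep} has norm at most $2\eto^{-\omega_0t/2}$.
Inserting $\gamma=\exp(-C_1\varepsilon^{-\beta/2})$, we find
$\omega_0/2\ge c\,a\exp(-Ca^{-\beta})$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:main} and Corollary \ref{cor:dos}}
\label{sec:proofmain}

We first split off a reference potential from the disorder. The positivity
argument in the following proof is the high temperature method of correlation
equations for Ising spins, cf.\ \cite{Callen,Israel}.

\begin{lemma}\label{lem:factor}
Let $\mu$ be of type $\beta$. There is $\delta_\mu>0$ with the following
property. Let $\Gamma,\Lambda$ be finite sets and let
$S\in\R^{\Gamma\times\Lambda}$ satisfy
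\[
\max_k\sum_j|S_{kj}|\le\delta_\mu,\qquad\max_j\sum_k|S_{kj}|\le\delta_\mu .
\]
Then $\mu^{\otimes\Gamma}$ is the law of $W'+SY$, where $Y$ has law
$\nu_\beta^{\otimes\Lambda}$ and $W'$ is a random vector in $\R^\Gamma$
independent of $Y$.
\end{lemma}

\begin{proof}
The factor $\mu_1$ can be absorbed into $W'$, so we assume $\mu=\mu_0$. If $\mu$
is Gaussian, let $\delta_\mu^2$ be its variance. The Schur test gives
$\|S\|\le\delta_\mu$, and we take $W'$ Gaussian with the appropriate mean and
covariance $\delta_\mu^2-SS^t\ge0$.

Now let $\beta=1$, with $|U'|\le L_0$ on $|\im z|<y_1$. Set
$\delta_\mu=\min(y_1/2,1/(4L_0))$. For $x\in\R^\Gamma$ define
\[
P(x)=\prod_{k\in\Gamma}\eto^{-U(x_k)},\qquad
P_S(x)=2^{-|\Lambda|}\sum_{\sigma\in\{\pm1\}^\Lambda}P(x+iS\sigma).
\]
The symmetry $\sigma\mapsto-\sigma$ shows that $P_S$ is real. In each variable we
have $|\eto^{-U(x+iy)}|\le\eto^{L_0|y|}\eto^{-U(x)}$. Hence $P_S$ is integrable
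and we may shift the contours in its Fourier transform. This gives
\[
\hat P_S(\xi)=\hat P(\xi)\prod_{j\in\Lambda}\cosh\big((S^t\xi)_j\big),
\qquad\text{i.e.}\qquad
\hat P(\xi)=\hat P_S(\xi)\,\E[\eto^{-i\xi\cdot SY}] .
\]
It remains to prove $P_S>0$, for then $P_S$ is a probability density and defines
$W'$. It is enough to prove $P_S(x)\ne0$ for all $S$ as in the statement, because
$P_{sS}(x)$ is real and continuous in $s\in[0,1]$, and positive at $s=0$.

Fix $x$. Every function on $\{\pm1\}^\Lambda$ has a unique expansion
$f=\sum_{B\subset\Lambda}f_B\sigma_B$ with $\sigma_B=\prod_{j\in B}\sigma_j$. The
norm $\|f\|_*=\sum_B|f_B|$ is submultiplicative. Let
$\Phi(\sigma)=-\sum_kU(x_k+i(S\sigma)_k)$. For $j\in\Lambda$ we write
$\Phi=\Phi_j+\sigma_jh_j$, where $\Phi_j$ and $h_j$ do not depend on $\sigma_j$.
Explicitly,
\[
h_j=-\frac i2\sum_kS_{kj}\int_{-1}^1
U'\Big(x_k+iS_{kj}s+i\sum_{j'\ne j}S_{kj'}\sigma_{j'}\Big)\diff s .
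\]
The argument of $U'$ differs from $x_k$ by a function of norm at most $y_1/2$,
and the $n$-th Taylor coefficient of $U'$ at $x_k$ is bounded by $L_0y_1^{-n}$.
So the integrand has norm at most $2L_0$, and
$\|h_j\|_*\le2L_0\delta_\mu\le\frac12$. The Taylor coefficients of $\tanh$ and
$\tan$ agree in absolute value, hence $\|\tanh h_j\|_*\le\tan\frac12<1$.

Let $z_B=\sum_\sigma\sigma_B\,\eto^{\Phi(\sigma)}$. If $j\in B$, summing first over
$\sigma_j$ gives
\[
z_B=\sum_\sigma\sigma_{B\setminus\{j\}}\tanh(h_j)\,\eto^{\Phi},
\qquad\text{so}\qquad
|z_B|\le\tan\tfrac12\,\max_{B'\subset\Lambda}|z_{B'}| .
\]
The maximum is positive, since $\eto^\Phi$ is not the zero function. It can
therefore be attained only at $B'=\emptyset$. Thus
$P_S(x)=2^{-|\Lambda|}z_\emptyset\ne0$.
\end{proof}

Next we choose $S$. Non-negative linear combinations of translates of a
sign-changing profile are a familiar device in Wegner estimates, see \cite{KV}.
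We need the following version.

\begin{lemma}\label{lem:kernel}
There is a strictly positive $\psi\in l^1(\Z^d)$, depending only on $u$ and
$\tau$, such that every $T$ with \eqref{eq:T} satisfies
\[
\sum_kT_{jk}\,\psi(k-y)\ge\frac\tau2\,\psi(j-y)
\qquad\forall j\in\Lambda,\ y\in\Z^d .
\]
\end{lemma}

\begin{proof}
Let $u_R$ be the restriction of $u$ to $\{|x|>R\}$. Choose $R$ with
$\|u_R\|_1\le\tau/12$, and then $b>0$ with $(\eto^{bR}-1)\|u\|_1\le\tau/4$. Set
\[
\psi=\sum_{n\ge0}(6u_R/\tau)^{*n}*\eto^{-b|\cdot|} .
\]
The series converges in $l^1$, and $u_R*\psi\le\frac\tau6\psi$. Being a positive
combination of translates of $\eto^{-b|\cdot|}$, the function $\psi$ satisfies
$|\psi(x')-\psi(x)|\le(\eto^{b|x'-x|}-1)\psi(x)$. Splitting the sum at
$|j-k|=R$, we get
\[
\sum_k|T_{jk}|\,|\psi(k-y)-\psi(j-y)|
\le\Big(\frac\tau4+\frac\tau6+\frac\tau{12}\Big)\psi(j-y)=\frac\tau2\,\psi(j-y).
\]
Since $\hat T_j\ge\tau$, the claim follows.
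\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Assume first that $T_{jk}=0$ for $k$ outside a finite set $\Gamma$. We apply Lemma
\ref{lem:factor} with $S_{ky}=\delta_\mu\psi(k-y)/\|\psi\|_1$, where $k\in\Gamma$
and $y\in\Lambda$. Then $\lambda V$ has the same law as $\lambda TW'+wY$, with
$w=\lambda TS$. By Lemma \ref{lem:kernel} all entries of $w$ are positive, and
\[
w_{jy}\ge a\coloneqq\frac{\lambda\tau\delta_\mu}{2\|\psi\|_1}\min_{|x|\le1}\psi(x)
\quad\text{for }|j-y|\le1,\qquad
\hat w_j\le\lambda\delta_\mu\|u\|_1\eqqcolon La .
\]
The numbers $a/\lambda$ and $L$ depend only on $\mu,u,\tau$. We condition on $W'$
and apply Theorem \ref{theo:overlap} with $v$ replaced by $v+\lambda TW'$. The
bound does not depend on $W'$, and \eqref{eq:main} follows.

In the general case we truncate $T$ to $|k|\le n$. Since $\Lambda$ is finite, the
truncated kernel satisfies \eqref{eq:T} with $\tau/2$ for all large $n$. The
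bound passes to the limit $n\to\infty$ by bounded convergence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dos}]
Taking the geometric mean with weights $1-\theta(m)$ and $\theta(m)$, we have for
$t\ge0$ and $n_0\in\R$
\begin{equation}\label{eq:mean}
\min\big(2\eto^{-mt},\,\eto^{2\eto dt-n_0}\big)\le2\eto^{-mt/2-\theta(m)n_0}.
\end{equation}
By \eqref{eq:main} and \eqref{eq:speed}, this bounds
$|\E[\eto^{-itH_\Lambda}]_{xy}|$ with $n_0=|x-y|$. Inserting \eqref{eq:main} and
this bound into \eqref{eq:laplace} proves (i). The right-hand side of
\eqref{eq:dos} is bounded by $2\eto^{-m|t|}$, so Fourier inversion gives (ii).
This bound on the Fourier transform is preserved by weak limits, which gives
(iii).
\end{proof}

\section{Applications to the Lloyd model}\label{sec:lloyd}

\subsection{Proof of Theorem \ref{theo:lloyd}}\label{sec:lloyd1}

For local times $\ell$ with sum $t$, set $n_k(\ell)=((T^t\ell)_k)_-$. Then
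\begin{equation}\label{eq:nk}
0\le n_k(\ell)\le\sum_j(T_{jk})_-\,\ell_j\le\kappa_kt .
\end{equation}
Only finitely many $\kappa_k$ are non-zero. For $0\le s\le1$ we define
\begin{align*}
f_s(\ell)&\coloneqq\exp\Big(-\lambda\,\ell\cdot\hat T-2s\lambda\sum_kn_k(\ell)\Big)\\
&=\exp\Big(-(1-s)\lambda\,\ell\cdot\hat T-s\lambda\sum_k|(T^t\ell)_k|\Big),
\end{align*}
where the second form follows from $|x|=x+2x_-$. By Theorem \ref{theo:path} and
\eqref{eq:cauchy},
\begin{equation}\label{eq:D}
\begin{split}
D(t)&\coloneqq\E[\eto^{-itH_\Lambda}]-\eto^{-it(H_0-i\lambda\hat T)}\\
&=\cP_t[f_1-f_0]=-2\lambda\sum_k\int_0^1\cP_t[n_kf_s]\diff s .
\end{split}
\end{equation}

\begin{lemma}\label{lem:interp}
With $m_1=\min(m(\lambda/2),\lambda\tau/2)$ we have
\begin{equation}\label{eq:interp}
\big\|\cP_t[\eto^{-i\ell\cdot q}f_s]\big\|\le2\eto^{-m_1t}
\qquad\forall q\in\R^\Lambda,\ s\in[0,1],\ t\ge0 .
\end{equation}
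\end{lemma}

\begin{proof}
The matrix in question is the averaged propagator of
$H_0+q+s\lambda V-i(1-s)\lambda\hat T$. For $s\le\frac12$ the imaginary part of
this operator is at most $-\lambda\tau/2$, which gives the bound.

Let $s\ge\frac12$, and let $\tilde W_j$, $j\in\Lambda$, be new independent Cauchy
variables. Since $\hat T_j\ell_j\ge0$, the same matrix is the averaged propagator
of $H_0+\tilde q+s\lambda V$, where
$\tilde q_j=q_j+(1-s)\lambda\hat T_j\tilde W_j$. We condition on $\tilde W$ and
apply Theorem \ref{theo:main}, noting that $m(s\lambda)\ge m(\lambda/2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:lloyd}]
We estimate $D(t)$ from above for all times, and from below for short times.

\paragraph{Upper bounds.}
Fix $k$ and $t$ with $h\coloneqq\kappa_kt>0$. For $x\ge-h$ the negative part of
$x$ coincides with a triangle function:
\[
x_-=h\max\big(1-|1+x/h|,0\big)
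=h\int_\R\eto^{-i\xi(1+x/h)}\,\frac{1-\cos\xi}{\pi\xi^2}\diff\xi .
\]
The Fej\'er kernel on the right is a probability density. By \eqref{eq:nk} we may
take $x=(T^t\ell)_k$. Then $\eto^{-i\xi x/h}=\eto^{-i\ell\cdot q}$ with the real
potential $q_j=\xi T_{jk}/h$, and \eqref{eq:interp} gives
\[
\|\cP_t[n_kf_s]\|\le2\kappa_kt\,\eto^{-m_1t}.
\]
On the other hand, $n_k$ vanishes unless the path visits a site within distance
$r$ of $k$. Such a path from $x$ to $y$ has at least $n_0=|x-k|+|k-y|-2r$ steps.
Since $|n_kf_s|\le\kappa_kt$, Eqs.\ \eqref{eq:speed} and \eqref{eq:mean} yield
\[
|\cP_t[n_kf_s]_{xy}|\le2\eto^{2r}\kappa_kt\,\eto^{-m_1t/2}\,
\eto^{-\theta(m_1)(|x-k|+|k-y|)} .
\]
We insert this into \eqref{eq:D} and integrate over $t$ as in \eqref{eq:laplace}.
For $\im z\ge0$ we obtain
\begin{equation}\label{eq:explicit}
\big|\bar G_\Lambda(z)_{xy}-G^{\rm ex}_\Lambda(z)_{xy}\big|
\le\frac{16\lambda\,\eto^{2r}}{m_1^2}\sum_k\kappa_k\,
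\eto^{-\theta(m_1)(|x-k|+|k-y|)} .
\end{equation}
This is \eqref{eq:local}. Since
$\bar\rho_\Lambda(E)=-(\pi|\Lambda|)^{-1}\im\trace\bar G_\Lambda(E)$, summing over
$x=y$ gives the upper bound in \eqref{eq:twosided}.

\paragraph{Lower bound.}
Let $\kappa_j'=\sum_k(T_{jk})_-$, so that $\kappa_j'\le\|u\|_1$ and
$\sum_{j\in\Lambda}\kappa_j'=\kappa|\Lambda|$. Let $t\le1$. The implied constants
below depend only on $d,u,\lambda$. The paths without steps contribute to
$\trace D(t)$ the amount
\[
-\sum_{x\in\Lambda}\eto^{-itv_x-\lambda t\hat T_x}
\big(1-\eto^{-2\lambda t\kappa_x'}\big)
=-2\lambda t\kappa|\Lambda|\,(1+O(t)).
\]
For a path with $n\ge1$ steps, \eqref{eq:nk} gives
$|f_1-f_0|\le2\lambda t\sum_{p=0}^n\kappa'_{x_p}$. There are at most $(2d)^n$ such
paths with a prescribed site $x_p$. The remaining contribution to the trace is
therefore bounded by
\[
2\lambda t\kappa|\Lambda|\sum_{n\ge1}(n+1)\frac{(2dt)^n}{n!}
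=2\lambda t\kappa|\Lambda|\,O(t).
\]
Hence there is $t_1=t_1(d,u,\lambda)>0$ such that
$\re\trace D(t)\le-\lambda t\kappa|\Lambda|$ for $0\le t\le t_1$.

The function $\rho^{\rm ex}_\Lambda$ is the averaged density of states of the
Lloyd model with the diagonal kernel $\hat T_j\delta_{jk}$. By \eqref{eq:dos}, for
$t\ge0$,
\[
\frac1{|\Lambda|}\trace D(t)
=\int_\R\eto^{-itE}\big(\bar\rho_\Lambda-\rho^{\rm ex}_\Lambda\big)(E)\diff E .
\]
We integrate against a fixed non-zero smooth function $\chi\ge0$ with compact
support in $(0,t_1)$. With $\hat\chi(E)=\int\eto^{-itE}\chi(t)\diff t$, this gives
\[
\lambda\kappa\int t\chi(t)\diff t\le\|\hat\chi\|_{L^1}\,
\sup_E\big|\bar\rho_\Lambda(E)-\rho^{\rm ex}_\Lambda(E)\big| ,
\]
which is the lower bound in \eqref{eq:twosided}.
\end{proof}

\subsection{Proof of Theorem \ref{theo:toy}}\label{sec:lloyd2}

\begin{proof}[Proof of Theorem \ref{theo:toy}]
We show that \eqref{eq:interp} holds here with $m_1=\lambda/4$. A contour shift
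gives, for all $\xi\in\R$,
\[
\eto^{-|\xi|}=\eto^{-\xi/2}\int_\R
\frac{\eto^{-ix\xi}\diff x}{\pi(1+(x-i/2)^2)} .
\]
The complex density has $L^1$ norm at most $2/\sqrt3$, because
$|1+(x-i/2)^2|\ge\frac34+x^2$. We use this formula for
$\xi_k=s\lambda(T^t\ell)_k$, $k=1,2$. Since
$\xi_1+\xi_2=s\lambda(1-\delta^2)(\ell_1+\ell_2)$, the function $f_s$ is the
product of
\[
\exp\Big(-\lambda(1-\tfrac s2)(1-\delta^2)(\ell_1+\ell_2)
-\lambda\sum_{j\ne1,2}\ell_j\Big)
\]
and a superposition of functions $\eto^{-i\ell\cdot q}$, with $q$ real, of total
weight at most $\frac43$. Each term of the superposition gives the propagator of
an operator with imaginary part at most $-\lambda/4$. This proves
\eqref{eq:interp}, and hence \eqref{eq:explicit}, with $m_1=\lambda/4$ and $r=1$.
We conclude by summing over $x=y$, using $\sum_k\kappa_k=2\delta^2$ and
$\sum_{x\in\Z^d}\eto^{-2\theta|x|}\le(1+\theta^{-1})^d$.
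\end{proof}

\appendix

\section{Semigroups and stable laws}\label{app}

\subsection{Bounded perturbations}

Let $\mathbf L$ generate a strongly continuous semigroup with
$\|\eto^{t\mathbf L}\|\le2\eto^{-\omega t}$, and let $\mathbf B$ be bounded. Then
$\mathbf L+\mathbf B$, with the domain of $\mathbf L$, generates a semigroup that
is given by the Dyson series in $\mathbf B$ and satisfies
\begin{equation}\label{eq:perturb}
\|\eto^{t(\mathbf L+\mathbf B)}\|\le2\eto^{(-\omega+2\|\mathbf B\|)t}.
\end{equation}
See \cite[Section III.1]{EN}.

\subsection{Damped unitary groups}

The passage from a resolvent inequality to observability is due to Burq and
Zworski \cite{BZ} and Miller \cite{Miller}, and the passage from observability to
decay goes back to Haraux \cite{Haraux}. We repeat the argument because we need
the dependence of the rate on $\gamma$.

\begin{lemma}\label{lem:damped}
Let $\bH$ be self-adjoint, $0\le\bN\le b$, and $M,K>0$. Assume that
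\begin{equation}\label{eq:hautus}
\|\Psi\|^2\le M^2\|(\bH-E)\Psi\|^2+K\langle\Psi,\bN\Psi\rangle
\end{equation}
for all $E\in\R$ and all $\Psi$ in the domain of $\bH$. Then for $\gamma>0$ and
$t\ge0$
\[
\|\eto^{t(-i\bH-\gamma\bN)}\|\le2\eto^{-\omega t},\qquad
\omega=\frac\gamma{4(K+2bM^2\gamma^2+2\pi M\gamma)} .
\]
\end{lemma}

\begin{proof}
Let $\Psi(t)$ be the orbit of a unit vector in the domain of $\bH$. Set
$t_0=2\pi M$ and $q=\|\Psi(t_0)\|^2$. The norm of $\Psi(t)$ is non-increasing, and
\[
2\gamma\int_0^{t_0}\langle\Psi,\bN\Psi\rangle\diff t=1-q .
\]
Let $\chi(t)=\sin(\pi t/t_0)$ on $[0,t_0]$, and extend $\chi\Psi$ by zero to $\R$.
Then $(\partial_t+i\bH)(\chi\Psi)=\chi'\Psi-\gamma\chi\bN\Psi$. We apply
\eqref{eq:hautus} to $\int\eto^{iEt}\chi(t)\Psi(t)\diff t$ and integrate over $E$.
Plancherel's theorem and $\|\bN\Psi\|^2\le b\langle\Psi,\bN\Psi\rangle$ give
\[
\int\chi^2\|\Psi\|^2\diff t\le2M^2\int(\chi')^2\|\Psi\|^2\diff t
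+K'\int\chi^2\langle\Psi,\bN\Psi\rangle\diff t ,
\]
where $K'=K+2bM^2\gamma^2$. Since $\int\chi^2=t_0/2$ and
$\int(\chi')^2=\pi^2/(2t_0)$, we obtain
\[
\frac{q\,t_0}2\le\frac{t_0}4+\frac{K'(1-q)}{2\gamma},
\qquad\text{i.e.}\qquad
1-q\ge\frac{\gamma t_0}{2(K'+\gamma t_0)}=2\omega t_0 .
\]
By density, the semigroup at time $t_0$ has norm at most $\eto^{-\omega t_0}$.
Iterating, its norm at time $t$ is at most $\eto^{-\omega(t-t_0)}$. Finally
$\omega t_0\le\frac14$, so $\eto^{\omega t_0}\le2$.
\end{proof}

\subsection{Stable laws}

\begin{lemma}\label{lem:stable}
For $1\le\alpha<2$, the law with Fourier transform $\eto^{-|t|^\alpha}$ is of
type~1.
\end{lemma}

\begin{proof}
For $h>0$ and a suitable $c_\alpha>0$ we have the L\'evy--Khintchine
representations
\[
|t|^\alpha=c_\alpha\int_0^\infty\frac{1-\cos tx}{x^{1+\alpha}}\diff x,\qquad
\log\cosh(ht)=\int_0^\infty\frac{1-\cos tx}{x\sinh(\pi x/(2h))}\diff x .
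\]
Since $\sinh y\ge y^\alpha/2$ for $y\ge0$, the first L\'evy density dominates the
second when $h$ is small. Then $\eto^{-|t|^\alpha}\cosh(ht)$ is the Fourier
transform of a probability measure $\mu_1$. For $\mu_0$ we take the law with
Fourier transform $1/\cosh(ht)$. It has
$U'(z)=\frac\pi{2h}\tanh\frac{\pi z}{2h}$, which is bounded on $|\im z|<h/2$.
\end{proof}

\end{document}
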